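\documentclass[oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{hypo}{Hypothesis}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sb{\mathbb{S}^1}
\def\Ac{\mathcal{A}}
\def\Bc{\mathcal{B}}
\def\Gc{\mathcal{G}}
\def\Kc{\mathcal{K}}
\def\Sc{\mathcal{S}}
\def\Tc{\mathcal{T}}
\def\Uc{\mathcal{U}}
\def\dist{\operatorname{dist}}
\def\adj{\operatorname{adj}}

\begin{document}

\begin{center}
{\large\bfseries The Kreiss Matrix Theorem for Finite Difference Schemes with a Boundary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

We prove that a constant coefficient finite difference scheme on a half-space, with an arbitrary numerical boundary condition, is stable in $\ell^2$ if and only if it satisfies the Kreiss resolvent condition. The scheme may be a system, implicit and multistep, in any space dimension. No dissipativity, non-glancing or Lopatinskii condition is assumed. The result comes from a uniform estimate for finite rank perturbations of Toeplitz operators with rational data: if the Kreiss constant is $\Kc$, the powers are bounded by $C\Kc^2(1+\log\Kc)^{1/2}$, where $C$ depends only on the size and the degrees of the data. This dependence on $\Kc$ is optimal. The same estimate characterizes $L^2$ well-posedness of constant coefficient evolution equations on a half-space.

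\vspace{6mm}

The open unit disk, the unit circle and the set $\{|z|>1\}$ are written $\D$, $\Sb$ and $\Uc$, and $B_\rho(z)$ is the open disk with center $z$ and radius $\rho$. We set $L^2:=L^2(\Sb;\C^m)$, with normalized measure. The formula $u(\zeta)=\sum_{j\ge0}u_j\zeta^j$ identifies $\ell^2(\N;\C^m)$ with the Hardy space $H^2\subset L^2$, and $P_+$ is the orthogonal projection onto $H^2$.

The \emph{Kreiss constant} of a bounded operator $T$ is
$$\Kc(T):=\sup_{z\in\Uc}\,(|z|-1)\,\|(z-T)^{-1}\|\in[1,+\infty].$$
It is infinite if the spectrum of $T$ meets $\Uc$.

A vector or matrix valued function is \emph{rational of degree at most $D$} if it equals $p/q$, where $p,q$ are polynomials of degree at most $D$, and $q$ is scalar with no zero on $\Sb$. An analytic function $\phi$ is \emph{algebraic of degree at most $D$} if $P(z,\phi(z))\equiv0$ for a nonzero polynomial $P$ of degree at most $D$.

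The letters $C,c$ and the sign $\lesssim$ stand for positive constants that depend only on the integer $N$ below, and on $D$ when a statement contains it. A degree, a dimension or a cardinality is called \emph{bounded} if it is at most such a constant.

\section{Introduction and main result}

\subsection{Context}

A scalar finite difference scheme on $\Z$ is a convolution operator, and its large time behavior is that of the convolution powers of a complex sequence. Building on \cite{Thomee,RS,CF1}, Coeuret \cite{Coe1} expanded these powers to any order, with generalized Gaussian remainders, for a class of dissipative schemes. See \cite{ARV} for several dimensions. Coeuret's method recovers the powers (the temporal Green's function) from the resolvent (the spatial Green's function). It does not need translation invariance, and it has been used in \cite{CF2,Coe2} to study the stability of schemes with a boundary. The question behind those works is which properties of the resolvent make a scheme stable.

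Without a boundary, the answer in $\ell^2$ is the Kreiss matrix theorem \cite{Kreiss62}. In the sharp form due to LeVeque, Trefethen and Spijker \cite{LT,Spijker}, it says that every $m\times m$ matrix $A$ satisfies
\begin{equation}\label{KMT}
\Kc(A)\le\sup_{n\ge0}\|A^n\|\le e\,m\,\Kc(A).
\end{equation}
Applied to the amplification matrix at each frequency, \eqref{KMT} shows that a scheme on $\Z^d$ is stable exactly when its Kreiss constant is finite.

On a half-space the normal variable cannot be removed by a Fourier transform. One is left with a finite rank perturbation of a Toeplitz operator, and \eqref{KMT} fails in infinite dimension. The theory of Gustafsson, Kreiss and Sundstr\"om \cite{GKS} therefore uses another notion, strong stability, which concerns zero initial data and includes an estimate of the boundary traces. Its relation with the boundedness of the powers was discussed by Trefethen \cite{Tre} and by Kreiss and Wu \cite{KW}. It is too demanding to characterize that boundedness: Coulombel and Faye \cite{CF2}, addressing a conjecture from \cite{Tre,KW}, found a class of power bounded schemes that violate the uniform Kreiss--Lopatinskii condition. We show that the Kreiss condition itself is necessary and sufficient, for every scheme.

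\subsection{Hypotheses}

The main estimate concerns the following operators.

\begin{hypo}\label{H1}
We have $m\le N$, and $T$ is the operator on $H^2$ given by
$$Tu=P_+(Au)+\sum_{i=1}^N\langle u,c_i\rangle\,b_i,$$
where the $m\times m$ matrix function $A$ and the vectors $b_i,c_i\in H^2$ are rational of degree at most $N$.
\end{hypo}

We call $A$ the symbol of $T$. The adjoint $T^*$ also satisfies Hypothesis \ref{H1}, with symbol $A^\sharp(\zeta):=A(1/\bar\zeta)^*$.

We next consider schemes with $s+1$ time levels on the grid $\N\times\Z^{d-1}$:
\begin{equation}\label{scheme}
Q_su^{n+s}+\dots+Q_1u^{n+1}+Q_0u^n=0,\qquad u^n\in\ell^2(\N\times\Z^{d-1};\C^m).
\end{equation}

\begin{hypo}\label{H2}
The operator $Q_s$ is invertible. Each $Q\in\{Q_0,\dots,Q_s\}$ has the form
$$(Qu)_{j,j'}=\sum_{k\ge0}\ \sum_{|l'|\le N}Q_{j,k,l'}\,u_{k,j'-l'}.$$
The matrices $Q_{j,k,l'}$ are arbitrary when $j<N$ and $k<N$. For all other $(j,k)$ they depend only on $(j-k,l')$, and they vanish if $|j-k|>N$.
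\end{hypo}

For $N$ large, this covers any finite stencil and any local boundary closure that is invariant under tangential translations. Ghost cells may be counted among the unknowns. The invertibility of $Q_s$ means that the scheme can be solved for the new time level. We say that \eqref{scheme} is \emph{stable} if the operator
$$\mathbf T:(u^n,\dots,u^{n+s-1})\longmapsto(u^{n+1},\dots,u^{n+s})$$
is power bounded.

\subsection{Main results and comparison to previous results}

\begin{theorem}\label{thMain}
For every $N$ there is a constant $C_N$ such that every operator satisfying Hypothesis \ref{H1} obeys
\begin{equation}\label{main}
\Kc(T)\le\sup_{n\ge0}\|T^n\|\le C_N\,\Kc(T)^2\,\big(1+\log\Kc(T)\big)^{1/2}.
\end{equation}
The dependence on $\Kc(T)$ is optimal. There are explicit three-point schemes $T_K$ on $\ell^2(\N;\C^4)$, $K=2,3,\dots$, which satisfy Hypothesis \ref{H1} with a fixed $N$, and for which
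$$\Kc(T_K)\le CK,\qquad\sup_{n\ge0}\|T_K^n\|\ge cK^2(\log K)^{1/2}.$$
\end{theorem}

The constant $C_N$ does not depend on the coefficients. One may therefore apply \eqref{main} to families of operators, indexed for instance by a time step or by a tangential frequency. The second choice gives our stability criterion.

\begin{theorem}\label{thScheme}
Under Hypothesis \ref{H2}, the scheme \eqref{scheme} is stable if and only if $Q(z):=\sum_{\sigma=0}^sz^\sigma Q_\sigma$ is invertible for all $z\in\Uc$ and
\begin{equation}\label{crit}
\sup_{1<|z|\le2}\,(|z|-1)\,\|Q(z)^{-1}\|<+\infty.
\end{equation}
\end{theorem}

Lemma \ref{lemTK} below turns \eqref{crit} into a finite dimensional condition. This has two consequences.

\begin{corollary}\label{cor}
Fix $d,m,s,N$ and consider the schemes that satisfy Hypothesis \ref{H2}.
\begin{enumerate}
\item[(a)] Stability is equivalent to a finite Boolean combination of polynomial inequalities in the real and imaginary parts of the coefficients.
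\item[(b)] If a scheme is unstable, then $\limsup_nn^{-\delta}\|\mathbf T^n\|>0$ for some $\delta>0$. In particular, a logarithmic bound on the powers implies stability.
\end{enumerate}
\end{corollary}

These statements relate to earlier work as follows.

$\bullet$ For a general operator on a Hilbert space, the Kreiss condition gives $\|T^n\|=O(n/\sqrt{\log n})$ \cite{BM,CCEL}, and no bound $O(n^{1-\varepsilon})$ holds \cite{STW}. Theorem \ref{thMain} gives a bound independent of $n$. Unlike \eqref{KMT}, that bound cannot be linear in $\Kc$.

$\bullet$ The resolvent form of strong stability \cite{GKS} implies \eqref{crit}, by dropping the trace terms. So \emph{every strongly stable scheme is power bounded}. This was proved by Wu \cite{Wu}, by Coulombel and Gloria \cite{CG} and by Coulombel \cite{Cou} under structural assumptions, such as an energy inequality for a one-step scheme or simple roots for the dispersion relation of a scalar multistep scheme. Those papers also estimate traces, which cannot be done under \eqref{crit} alone.

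$\bullet$ The closest results beyond strong stability concern scalar explicit dissipative schemes in one dimension. Coulombel and Faye \cite{CF2} treat simple eigenvalues on $\Sb$ away from the essential spectrum, and Coeuret \cite{Coe2} treats a simple embedded eigenvalue. Bellotti and Tenna \cite{BT} describe the large time behavior of multistep schemes such as leap-frog with a boundary. Theorem \ref{thScheme} settles $\ell^2$ stability with no restriction on the peripheral spectrum. It allows glancing modes, crossing modes, characteristic boundaries and surface waves.

$\bullet$ The papers \cite{Coe1,CF2,Coe2} give pointwise information and results in $\ell^q$ for $q\neq2$. We obtain neither. We also do not treat domains with two boundaries.

\subsection{Extending the result to differential operators}

Let $P(\partial)$ be an $m\times m$ differential operator with constant coefficients, of any order and type, and let $\R^d_+:=\{x_1>0\}$. A \emph{realization} of $P(\partial)$ is an operator $\Ac$ in $L^2(\R^d_+;\C^m)$ whose domain contains $C_c^\infty(\R^d_+;\C^m)$, and such that $\Ac u=P(\partial)u$ in the sense of distributions. The domain encodes the boundary condition.

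\begin{theorem}\label{thPDE}
Let $\Ac$ be a realization of $P(\partial)$ that commutes with tangential translations. Then $\Ac$ generates a $C_0$-semigroup if and only if there are $\beta\in\R$ and $K\ge1$ such that $\lambda-\Ac$ is invertible for $\Re\lambda>\beta$, with
$$\|(\lambda-\Ac)^{-1}\|\le\frac K{\Re\lambda-\beta}.$$
In that case $\|e^{t\Ac}\|\le CK^2(1+\log K)^{1/2}e^{\beta t}$, where $C$ depends only on $m$ and on the order of $P$.
\end{theorem}

Thus the Hille--Yosida inequalities for all powers of the resolvent follow from the first one. For the Cauchy problem on $\R^d$, this is a theorem of Kreiss \cite{Kreiss59}.

\subsection{Plan of the paper}

Section \ref{secSpatial} describes the resolvent and shows that it depends semialgebraically on all the data. This property replaces the explicit expansions of \cite{Coe1,CF2,Coe2}. Section \ref{secTemporal} proves \eqref{main}. Section \ref{secClosing} deduces Theorems \ref{thScheme} and \ref{thPDE} and Corollary \ref{cor}. The examples $T_K$ are in Section \ref{secExample}, and two auxiliary proofs are in the appendix.

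Several ingredients are borrowed. The integration by parts in Cauchy's formula, followed by a bound on a total variation, comes from \cite{LT,Spijker}. Square integrals of the resolvent are a classical test for boundedness \cite{Gom,SF}. Doubling inequalities for algebraic functions are studied in \cite{RY}. Lemma \ref{lemFlat} is a version of James's tree argument \cite{James}.

\section{Spatial Green's function}\label{secSpatial}

\subsection{Structure of the resolv**ent}

If a polynomial $q$ has no zero on $\Sb$, then $qH^2$ is the closed space of functions that vanish at the zeros of $q$ in $\D$, with multiplicities. Its orthogonal complement is spanned by derivatives of Szeg\H{o} kernels at these zeros, and consists of rational functions of degree at most $\deg q$. The following lemma is proved in the appendix.

\begin{lemma}\label{lemStruct}
If $T$ satisfies Hypothesis \ref{H1}, there are a polynomial $q$ with no zero on $\Sb$ and a space $\Bc\subset L^2$ of rational functions such that
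\begin{equation}\label{struct}
Tu-Au\in\Bc\quad\text{for }u\in H^2,\qquad Tu=Au\quad\text{for }u\in qH^2.
\end{equation}
The degree of $q$, the dimension of $\Bc$ and the degrees of its elements are bounded. Conversely, suppose that a bounded operator $T$ on $H^2$ satisfies \eqref{struct}, and that these quantities, $m$ and the degree of $A$ are at most $N$. Then $T$ satisfies Hypothesis \ref{H1} with an integer that depends only on $N$.
\end{lemma}

Until the end of Section \ref{secTemporal}, $T$ satisfies Hypothesis \ref{H1}. We write $R(z):=(z-T)^{-1}$, and $R_0(z)$ denotes multiplication by $(z-A)^{-1}$ on $L^2$. If $A=p_A/q_A$, we set
$$\Delta_z(\zeta):=q(\zeta)\det\big(zq_A(\zeta)-p_A(\zeta)\big).$$
This is a polynomial of bounded degree in $(z,\zeta)$.

\begin{lemma}\label{lemDelta}
Assume that $z-A(\zeta)$ is invertible for all $\zeta\in\Sb$.
\begin{enumerate}
\item[(a)] If $f\in\Delta_zH^2$, then $R_0(z)f\in H^2$ and $(z-T)R_0(z)f=f$. Moreover $R_0(z)$ maps $\Delta_z^2H^2$ into $\Delta_zH^2$.
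\item[(b)] If $u\in H^2$ and $(z-T)u$ is rational of degree at most $D$, then $u$ is rational of bounded degree.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(z-A)^{-1}\Delta_z=q\,q_A\adj(zq_A-p_A)$, so (a) follows from \eqref{struct}. In (b), put $f=(z-T)u$. Then $u=(z-A)^{-1}(f+b)$ with $b=Tu-Au\in\Bc$.
\end{proof}

\begin{lemma}\label{lemCauchy}
Let $\Kc:=\Kc(T)<\infty$. For all $\zeta\in\Sb$ we have $\Kc(A(\zeta))\le\Kc$ and $\sup_n\|A(\zeta)^n\|\le em\Kc$. Moreover, for $r=1+\gamma>1$ and $v\in\C^m$,
\begin{equation}\label{sq0}
\gamma\int_0^{2\pi}\big|(re^{i\theta}-A(\zeta))^{-1}v\big|^2d\theta\lesssim\Kc^2|v|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be a trigonometric polynomial. For large $k$, the function $\zeta^ku$ lies in $H^2$, and it tends weakly to $0$. Since $T-A$ has finite rank,
$$\|(z-A)u\|=\lim_k\|(z-T)\zeta^ku\|\ge(|z|-1)\|u\|/\Kc.$$
As $A$ is continuous, this gives $\Kc(A(\zeta))\le\Kc$. The bound on the powers is \eqref{KMT}, and \eqref{sq0} follows from the Neumann series and Parseval's identity.
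\end{proof}

\subsection{Semialgebraic dependence on the data}

We use three standard facts, for which we refer to \cite{BCR}.
\begin{itemize}
\item[(S1)] Boolean operations and quantifiers over real variables preserve semialgebraic sets (Tarski--Seidenberg).
\item[(S2)] Let $E\subset\R^p\times\R^k$ be semialgebraic. The number of connected components of the fiber $E_t\subset\R^k$ has a bound independent of $t$. If $E_t$ has empty interior, it lies in the zero set of a nonzero polynomial whose degree has a bound independent of $t$.
\item[(S3)] A positive semialgebraic function of $K>1$ is equivalent to $aK^\delta$ as $K\to\infty$, for some $a>0$ and $\delta\in\R$.
\end{itemize}

We describe rational functions of bounded degree, and hence the operators of Hypothesis \ref{H1}, by their coefficients. Sums, products and equality are then semialgebraic. So is the relation $g=P_+f$: it says that $g$ has no pole in $\overline\D$, and that $f-g$ has all its poles in $\D$ and vanishes at infinity. So is the inner product, because $\langle f,g\rangle=P_+(g^\sharp f)(0)$. Hence the equation $(z-T)u=f$ is a semialgebraic condition on $(T,z,u,f)$, when $u$ and $f$ are rational of bounded degree.

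Fix $D_0=D_0(N)$ with $\deg\Delta_z\le D_0$. For $K\ge1$, let $\Tc_K$ be the set of operators satisfying Hypothesis \ref{H1} such that, for all $z\in\Uc$:
\begin{enumerate}
\item[(i)] for all $\zeta\in\Sb$, the matrix $z-A(\zeta)$ has an inverse of norm at most $K/(|z|-1)$;
\item[(ii)] for every $f\in H^2$ that is rational of degree at most $D_0$, the equation $(z-T)u=f$ has a solution $u\in H^2$ with $\|u\|\le K\|f\|/(|z|-1)$.
\end{enumerate}

\begin{lemma}\label{lemTK}
The set $\{(K,T):T\in\Tc_K\}$ is semialgebraic, and
$$\Kc(T)\le K\ \Longrightarrow\ T\in\Tc_K\ \Longrightarrow\ \Kc(T)\le2K.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lemDelta}(b), the solution in (ii) is rational of bounded degree. The first claim thus follows from (S1). The first implication follows from Lemma \ref{lemCauchy}.

Let $T\in\Tc_K$, $z\in\Uc$ and $f\in H^2$. Split $f$ along $\Delta_zH^2$ and its orthogonal complement. Apply Lemma \ref{lemDelta}(a) and (i) to the first part, and (ii) to the second. This gives a solution of $(z-T)u=f$ with $\|u\|\le2K\|f\|/(|z|-1)$. So $z-T$ is onto for every $z\in\Uc$. It cannot be onto at a boundary point of the spectrum. Hence the spectrum does not meet $\Uc$, and $\Kc(T)\le2K$.
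\end{proof}

It follows that, for $T\in\Tc_K$, $z\in\Uc$ and $f$ rational of bounded degree, the vectors $R(z)f$, $R(z)^2f$ and $R_0(z)f$ are rational of bounded degree and depend semialgebraically on $(T,z,f)$. We now continue the boundary terms of $R(z)f$ through the unit circle.

\begin{lemma}\label{lemAlg}
Let $\Kc(T)<\infty$, let $f\in H^2$ be rational of degree at most $D$, and let $(\beta_i)$ be an orthonormal basis of $\Bc$. Then
$$(z-A)R(z)f=f+\sum_i\phi_i(z)\beta_i,\qquad z\in\Uc,$$
where each $\phi_i$ is holomorphic and algebraic of bounded degree. There is a nonempty set $\Sigma\subset\Sb$ of bounded cardinality with the following property. If $\omega\in\Sb$ and $2\rho\le\dist(\omega,\Sigma)$, every $\phi_i$ extends holomorphically from $B_\rho(\omega)\cap\Uc$ to $B_\rho(\omega)$.
\end{lemma}

\begin{proof}
The formula holds with $\phi_i(z)=\langle(T-A)R(z)f,\beta_i\rangle$. This is holomorphic in $z$ and semialgebraic in all the data. By (S2), the restrictions of $\Re\phi_i$ and $\Im\phi_i$ to the interval $(1,2)$ are algebraic of bounded degree. Sums and products of algebraic functions of bounded degree are again of bounded degree, by taking resultants. So $P_i(z,\phi_i(z))=0$ on $(1,2)$, and hence on $\Uc$, for a nonzero polynomial $P_i$ of bounded degree. We may take $P_i$ irreducible.

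Let $\Sigma_0$ be the set of zeros of the leading coefficients and of the discriminants of the $P_i(z,\cdot)$. Define $\Sigma:=\{1\}\cup\{w/|w|:w\in\Sigma_0,\ w\ne0\}$. We have $|\omega-w/|w||\le2|\omega-w|$ and $\rho\le1$, so $B_\rho(\omega)$ does not meet $\Sigma_0$. On this disk the roots of $P_i(z,\cdot)$ are holomorphic and distinct. One of them agrees with $\phi_i$ on the connected set $B_\rho(\omega)\cap\Uc$.
\end{proof}

\section{Temporal Green's function}\label{secTemporal}

\subsection{Plan of the proof of the estimate \eqref{main}}

The lower bound in \eqref{main} follows from the Neumann series. For the upper bound we assume that $\Kc:=\Kc(T)$ is finite, and we set
$$X:=\Kc^2(1+\log\Kc)^{1/2}.$$
Throughout, $r=1+\gamma$ with $0<\gamma\le1$. The central estimate is the following one.

\begin{lemma}\label{lemSquare}
If $f\in H^2$ is rational of degree at most $D$, then
$$\gamma\int_0^{2\pi}\|R(re^{i\theta})f\|^2d\theta\lesssim X^2\|f\|^2.$$
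\end{lemma}

The Kreiss condition alone would give this with a loss of a factor $1/\gamma$. We proceed in four steps.

$\bullet$ \textbf{Step 1.} Along each radius, the Abel means of $f$ vary on only a few dyadic scales.

$\bullet$ \textbf{Step 2.} Away from $\Sigma$, the integral over an arc of length $\ell$ is controlled by the resolvent at distance $\ell$ from the circle. Together with Step 1, this proves Lemma \ref{lemSquare}.

$\bullet$ \textbf{Step 3.} The boundary part of the resolvent sees an arbitrary vector only through rational vectors of bounded degree, with square summable coefficients.

$\bullet$ \textbf{Step 4.} We insert this decomposition in Cauchy's formula.

\subsection{Step 1: Abel means of a rational vector}

For $\sigma\in\Sb$, $t>0$ and a unit vector $f$, let
$$\Pi_t:=t\sigma R\big((1+t)\sigma\big),\qquad\psi_\sigma(t):=\|\Pi_t(I-\Pi_t)f\|.$$
We have $\|\Pi_t\|\le\Kc(T)$. The next lemma uses only the geometry of Hilbert spaces, and is proved in the appendix.

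\begin{lemma}\label{lemFlat}
For each $K\ge1$ there is $\Lambda(K)<\infty$ with the following property. If $\Kc(T)\le2K$, $\|f\|=1$, and $\psi_\sigma>1/K$ on an interval $[t_-,t_+]$, then $t_+/t_-\le\Lambda(K)$.
\end{lemma}

The bound $\Lambda(K)$ is very large. For rational vectors it improves itself to a power of $K$.

\begin{lemma}\label{lemLP}
If $f\in H^2$ is a unit vector that is rational of degree at most $D$, then for all $\sigma\in\Sb$,
$$\sum_{k\ge0}\min\big(1,\psi_\sigma(2^{-k})\big)^2\lesssim1+\log\Kc.$$
\end{lemma}

\begin{proof}
For $K\ge1$, consider all operators in $\Tc_K$, all such vectors $f$, all $\sigma$, and all intervals $[t_-,t_+]$ on which $\psi_\sigma>1/K$. Let $\lambda(K)\ge1$ be the supremum of the ratios $t_+/t_-$. This function is nondecreasing. It is finite by Lemmas \ref{lemTK} and \ref{lemFlat}, and semialgebraic by (S1). By (S3), $\lambda(K)\le(2K)^C$.

Return to the given operator $T$, and let $K\ge\Kc$, so that $T\in\Tc_K$. By (S2), the set $\{t>0:\psi_\sigma(t)>1/K\}$ is a union of a bounded number of intervals. Therefore
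$$\#\{k:\psi_\sigma(2^{-k})>1/K\}\lesssim\log(2K).$$
Use this with $K=2^i\Kc$, $i\ge0$. The sum in the statement is at most
$$C\log(2\Kc)+C\sum_{i\ge0}4^{-i}\log(2^{i+2}\Kc).\qedhere$$
\end{proof}

\subsection{Step 2: Proof of Lemma \ref{lemSquare}}

For $\omega\in\Sb$ and $\ell>0$, define
$$J:=\{\theta:|e^{i\theta}-\omega|\le\ell\},\qquad W:=B_{\ell/4}\big((1+\ell)\omega\big),\qquad W':=B_{\ell/2}\big((1+\ell)\omega\big).$$

We recall Cartwright's theorem \cite[Chapter 2]{Hayman}. If $\phi=\sum a_kz^k$ is holomorphic in $\D$ and takes no value more than $p$ times, then
$$|\phi(z)|\le C_p(1-|z|)^{-2p}\max_{k\le p}|a_k|.$$
A nonconstant algebraic function of degree at most $D$ on a disk satisfies an irreducible equation, so it takes no value more than $D$ times. Map $\D$ conformally onto $B_{8\ell}(\omega)$, sending $0$ to the center of $W$, and bound the $a_k$ by Cauchy's inequalities. We find that every $\phi$ that is holomorphic on $B_{8\ell}(\omega)$ and algebraic of bounded degree satisfies
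\begin{equation}\label{doubling}
\sup_{B_{4\ell}(\omega)}|\phi|\lesssim\sup_W|\phi|.
\end{equation}

\begin{lemma}\label{lemArc}
Let $\zeta\in\Sb$ and $\gamma\le\ell\le1$. Let $v:B_{8\ell}(\omega)\to\C^m$ be holomorphic, with coordinates that are algebraic of degree at most $D$. Then $y(z):=(z-A(\zeta))^{-1}v(z)$ satisfies
$$\gamma\int_J|y(re^{i\theta})|^2d\theta\lesssim\Kc^2\ell^2\sup_W|y|^2.$$
\end{lemma}

\begin{proof}
Write $A$ for $A(\zeta)$ and set $S:=\sup_W|y|$. Let $\chi(z)$ be the product of the factors $(z-a)/\ell$, over the eigenvalues $a$ of $A$ in $B_{8\ell}(\omega)$, counted with multiplicity. On that disk $|\chi|\le16^m$, and $\chi y$ is holomorphic with algebraic coordinates of bounded degree. By \eqref{doubling}, $|\chi y|\lesssim S$ on the closure of $B_{4\ell}(\omega)$.

Choose a circle with center $\omega$ and radius in $[3\ell,4\ell]$ that stays at distance at least $\ell/(4m)$ from all the eigenvalues. On this circle $|y|\lesssim S$. Hence the vector
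$$g:=\frac1{2\pi i}\oint y(w)\,dw$$
satisfies $|g|\lesssim\ell S$. Let $z=re^{i\theta}$ with $\theta\in J$, so that $|z-\omega|\le2\ell$. We apply the identity
$$\frac{(w-A)^{-1}}{w-z}=(z-A)^{-1}\Big(\frac1{w-z}-(w-A)^{-1}\Big)$$
to $v(w)$ and integrate over the circle. This gives
$$\frac1{2\pi i}\oint\frac{y(w)}{w-z}\,dw=y(z)-(z-A)^{-1}g.$$
The left side is $O(S)$. By \eqref{sq0}, we conclude that
$$\gamma\int_J|y|^2d\theta\lesssim\gamma\ell S^2+\Kc^2|g|^2\lesssim\Kc^2\ell^2S^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemSquare}]
Assume $\|f\|=1$ and take $\Sigma$ from Lemma \ref{lemAlg}. The angles with $\dist(e^{i\theta},\Sigma)\le32\gamma$ form a set of measure $O(\gamma)$. By the Kreiss condition they contribute $O(\Kc^2)$.

Every other point $\omega\in\Sb$ satisfies
\begin{equation}\label{whitney}
16\ell<\dist(\omega,\Sigma)=|\omega-\sigma|\le32\ell
\end{equation}
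for some $\sigma\in\Sigma$ and some $\ell=2^{-k}\in(\gamma,1]$. For given $(\sigma,\ell)$, these points are covered by a bounded number of arcs $J$ whose centers satisfy \eqref{whitney}. Fix such an arc. Set
$$z':=(1+\ell)\sigma,\qquad p:=\Pi_\ell f,\qquad h(z):=(z-\sigma)R(z)f-p.$$
Since $(z-T)p=(z-z')p+(z'-\sigma)f$, we also have
$$h(z)=(z-z')R(z)(f-p).$$

On $W'$ we have $|z|-1\ge\ell/2$ and $|z-\sigma|+|z-z'|\lesssim\ell$. The first expression for $h$ gives $\|h\|\lesssim\Kc$ there. The second one, with $R(z)=(I+(z'-z)R(z))R(z')$, gives $\|h\|\lesssim\Kc\psi_\sigma(\ell)$. Thus
\begin{equation}\label{hbound}
\sup_{W'}\|h\|\lesssim\Kc\min\big(1,\psi_\sigma(\ell)\big).
\end{equation}

By Lemma \ref{lemAlg},
$$(z-A)h(z)=(z-\sigma)\Big(f+\sum_i\phi_i(z)\beta_i\Big)-(z-A)p.$$
For each fixed $\zeta\in\Sb$, the right side extends holomorphically in $z$ to $B_{8\ell}(\omega)$, and its coordinates are algebraic of bounded degree. So Lemma \ref{lemArc} applies to $y(z)=h(z)(\zeta)$. By subharmonicity, $\sup_W|y|^2$ is at most a constant times the mean of $|y|^2$ over $W'$. Integrating in $\zeta$ and using \eqref{hbound}, we obtain
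$$\gamma\int_J\|h(re^{i\theta})\|^2d\theta\lesssim\Kc^4\ell^2\min\big(1,\psi_\sigma(\ell)\big)^2.$$
For $z=re^{i\theta}$ with $\theta\in J$ we have $|z-\sigma|\ge\ell$. Also $R(z)f=(h(z)+p)/(z-\sigma)$ and $\|p\|\le\Kc$. Therefore
$$\gamma\int_J\|R(re^{i\theta})f\|^2d\theta\lesssim\Kc^4\min\big(1,\psi_\sigma(\ell)\big)^2+\Kc^2\,\frac\gamma\ell.$$
We sum over $\sigma\in\Sigma$ and $\ell=2^{-k}>\gamma$, and apply Lemma \ref{lemLP}.
\end{proof}

\subsection{Step 3: Reduction to rational vectors}

\begin{lemma}\label{lemDecomp}
Let $f\in H^2$ and $r>1$. There is a finite family of intervals $I_i\subset[0,2\pi)$, unit vectors $e_i\in H^2$ that are rational of bounded degree, and numbers $F_i\ge0$, such that:
\begin{enumerate}
\item[(a)] each $\theta$ belongs to a bounded number of the $I_i$;
\item[(b)] $\sum_iF_i^2\lesssim\|f\|^2$;
\item[(c)] for each $\theta$ there are coefficients $\alpha_i(\theta)$ with
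$$|\alpha_i(\theta)|\lesssim F_i\mathbf 1_{I_i}(\theta),\qquad f-\sum_i\alpha_i(\theta)e_i\in\Delta_{re^{i\theta}}^2H^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D:=2D_0$, and let $d_h$ be the hyperbolic distance in $\D$. The set
$$\Gamma:=\{\zeta\in\D:\Delta_z(\zeta)=0\text{ for some }z\text{ with }|z|=r\}$$
is compact, because these polynomials do not vanish on $\Sb$. It is semialgebraic of dimension at most one. By (S2), it has a bounded number of components and lies in a real algebraic curve of bounded degree. By the Cauchy--Crofton formula, its length in any disk of radius $t$ is $O(t)$.

Choose a maximal subset $\Sc\subset\Gamma$ whose points are at mutual hyperbolic distance at least $1$. For $a\in\Sc$ put
$$F(a):=(1-|a|)^{1/2}\max_{d_h(\zeta,a)\le2D}|f(\zeta)|.$$

\emph{Square summability.} The open hyperbolic disks of radius $1/2$ around the points of $\Sc$ are disjoint. A bounded number of them contain a whole component of $\Gamma$. In each of the others, $\Gamma$ has length at least $c(1-|a|)$. Hence
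$$\sum_{a\in\Sc\cap B_t(\omega)}(1-|a|)\lesssim t\qquad(\omega\in\Sb,\ t>0).$$
This inequality persists if each mass $1-|a|$ is moved to a point where the maximum defining $F(a)$ is attained. Carleson's embedding theorem \cite[Chapter II]{Garnett} states that a measure $\mu$ on $\D$ with $\mu(B_t(\omega))\lesssim t$ satisfies $\int|f|^2d\mu\lesssim\|f\|^2$. So
\begin{equation}\label{carleson}
\sum_{a\in\Sc}F(a)^2\lesssim\|f\|^2.
\end{equation}

\emph{The family.} Let
$$k_a(\zeta):=\frac{(1-|a|^2)^{1/2}}{1-\bar a\zeta},\qquad\varphi_a(\zeta):=\frac{\zeta-a}{1-\bar a\zeta}.$$
Let $\mathscr E_a$ consist of the unit vectors $k_a\varphi_a^lv$, where $0\le l<D$ and $v$ runs through the canonical basis of $\C^m$. Let $E_a$ be the set of $\theta\in[0,2\pi)$ such that $\Delta_{re^{i\theta}}$ has a zero at hyperbolic distance less than $1$ from $a$. By (S2), $E_a$ is a union of a bounded number of intervals. Since $\Sc$ is separated, each $\theta$ lies in a bounded number of sets $E_a$.

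An index $i$ consists of a point $a\in\Sc$, a component $I_i$ of $E_a$ and a vector $e_i\in\mathscr E_a$. We set $F_i:=F(a)$. Then (a) holds, and (b) follows from \eqref{carleson}.

\emph{Interpolation.} Fix $\theta$. Let $w_1,\dots,w_\nu$, with $\nu\le D$, be the zeros of $\Delta^2_{re^{i\theta}}$ in $\D$, repeated according to multiplicity. Let $\Omega$ be a connected component of the union of the open hyperbolic disks of radius $1$ around them. Choose $a\in\Sc$ at distance less than $1$ from one of the zeros in $\Omega$. Then $\theta\in E_a$, and $d_h(\cdot,a)\le2D$ on $\overline\Omega$.

We use the variable $y=\varphi_a(\zeta)$. Put $g(y):=f(\zeta)/k_a(\zeta)$ and $Z(y):=\prod_j(y-\varphi_a(w_j))$. The boundary of $\varphi_a(\Omega)$ consists of circular arcs of total length at most $2\pi D$. On it we have $|y|\le1-c$, and $y$ is at hyperbolic distance at least $1$ from every zero of $Z$. So $|Z|\ge c$ and $|g|\lesssim F(a)$ there. Consider Hermite's integral
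$$\pi_\Omega(x):=\frac1{2\pi i}\int_{\partial\varphi_a(\Omega)}\frac{Z(y)-Z(x)}{y-x}\,\frac{g(y)}{Z(y)}\,dy.$$
It is a polynomial of degree less than $D$, with coefficients $O(F(a))$. By Cauchy's formula, it agrees with $g$ at the zeros of $Z$ inside $\varphi_a(\Omega)$ and vanishes at the other zeros of $Z$, with multiplicities in both cases. Hence
$$f-\sum_\Omega k_a\,\pi_\Omega(\varphi_a)$$
vanishes at all the $w_j$, with multiplicities; here $a$ depends on $\Omega$. This proves (c).
\end{proof}

\subsection{Step 4: End of the proof of the estimate \eqref{main}}

Define the boundary part of the resolvent, acting on $H^2$, by
$$\Gc(z):=R(z)-P_+R_0(z).$$
Its derivative is $\Gc'(z)=-R(z)^2+P_+R_0(z)^2$. By Lemma \ref{lemDelta}(a), $\Gc'(z)$ vanishes on $\Delta_z^2H^2$. The adjoint $\Gc(z)^*$ is the boundary part of the resolvent of $T^*$ at $\bar z$, so it has the same property with the polynomial attached to $T^*$.

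Let $n\ge1$, $\gamma:=1/(n+1)$ and $f,g\in H^2$. Cauchy's formula and an integration by parts give
$$\langle T^nf,g\rangle-\langle A^nf,g\rangle=-\frac1{2\pi i(n+1)}\oint_{|z|=r}z^{n+1}\langle\Gc'(z)f,g\rangle\,dz.$$
We have $\|A^nf\|\le em\Kc\|f\|$ and $r^{n+2}\le2e$. It is therefore enough to prove that
\begin{equation}\label{goal}
\gamma\int_0^{2\pi}\big|\langle\Gc'(re^{i\theta})f,g\rangle\big|\,d\theta\lesssim X\|f\|\|g\|.
\end{equation}

Apply Lemma \ref{lemDecomp} to $T$ and $f$, which gives $(I_i,e_i,F_i)$. Apply it to $T^*$ and $g$, with $\theta$ replaced by $-\theta$, which gives $(I'_j,e'_j,G_j)$. The left side of \eqref{goal} is then at most
\begin{equation}\label{bilinear}
C\sum_{i,j}F_iG_j\nu_{ij},\qquad\nu_{ij}:=\gamma\int_{I_i\cap I'_j}\big|\langle\Gc'(re^{i\theta})e_i,e'_j\rangle\big|\,d\theta.
\end{equation}

\begin{lemma}\label{lemRows}
We have $\sup_i\sum_j\nu_{ij}^2\lesssim X^2$ and $\sup_j\sum_i\nu_{ij}^2\lesssim X^2$.
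\end{lemma}

\begin{proof}
The second inequality is the first one for $T^*$. Fix $i$, and define $M\ge0$ by the area integral
$$M(\theta)^2:=\gamma^{-2}\iint_{B_{\gamma/2}(re^{i\theta})}\|\Gc(w)e_i\|^2.$$
We use Fubini's theorem, and then Lemma \ref{lemSquare} and \eqref{sq0} on the circles of radius between $1+\gamma/2$ and $1+3\gamma/2$. This gives
\begin{equation}\label{Mbound}
\gamma\int_0^{2\pi}M^2d\theta\lesssim X^2.
\end{equation}
By Cauchy's inequalities,
\begin{equation}\label{Mlocal}
\|\Gc(re^{i\theta})e_i\|+\gamma\|\Gc'(re^{i\theta})e_i\|\lesssim M(\theta_0)\qquad\text{if }|\theta-\theta_0|\le\gamma/8.
\end{equation}
Let $I:=I_i\cap I'_j$. We claim that
\begin{equation}\label{nu}
\nu_{ij}^2\lesssim\gamma\int_IM^2d\theta.
\end{equation}

If $|I|\le\gamma/8$, then $\nu_{ij}\lesssim\int_IM$ by \eqref{Mlocal}, and \eqref{nu} follows from the Cauchy--Schwarz inequality.

If $|I|>\gamma/8$, consider the smooth function $\phi(\theta):=\langle\Gc(re^{i\theta})e_i,e'_j\rangle$. It is semialgebraic in $e^{i\theta}$ and in all the data. By (S2), the level sets of $\Re\phi$ and $\Im\phi$ have a bounded number of components. The total variation of $\phi$ on $I$ is thus $O(\sup_I|\phi|)$, and $\nu_{ij}\lesssim\gamma\sup_I|\phi|$. By \eqref{Mlocal}, we have $\sup_I|\phi|\lesssim M(\theta_0)$ for all $\theta_0$ in a subinterval of $I$ of length $\gamma/8$. This gives \eqref{nu} again.

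The intervals $I'_j$ have bounded overlap. So we may sum \eqref{nu} over $j$ and use \eqref{Mbound}.
\end{proof}

We now bound \eqref{bilinear}. Without changing the $\nu_{ij}$ or the bound on the overlap, we may take all the intervals closed on the left and open on the right. If two such intervals meet, one of them contains the left endpoint of the other.

Write $i\to j$ if $I_i$ contains the left endpoint of $I'_j$. For each $j$, this holds for a bounded number of indices $i$. By Lemma \ref{lemRows} and the Cauchy--Schwarz inequality, used twice,
$$\sum_{i\to j}F_iG_j\nu_{ij}\lesssim X\sum_iF_i\Big(\sum_{j:\,i\to j}G_j^2\Big)^{1/2}\lesssim X\Big(\sum_iF_i^2\Big)^{1/2}\Big(\sum_jG_j^2\Big)^{1/2}.$$
The remaining pairs are treated symmetrically, with the second inequality of Lemma \ref{lemRows}. Lemma \ref{lemDecomp}(b) now gives \eqref{goal}. The estimate \eqref{main} is proved.\hfill$\Box$

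\section{Closing arguments: Theorems \ref{thScheme} and \ref{thPDE} and Corollary \ref{cor}}\label{secClosing}

\subsection{Proof of Theorem \ref{thScheme}}

Consider the equation $(z-\mathbf T)U=F$, with components numbered from $0$ to $s-1$. Its first $s-1$ lines read $U_{\sigma+1}=zU_\sigma-F_\sigma$. The last line then becomes
$$Q(z)U_0=Q_sF_{s-1}+\sum_{\sigma<s-1}C_\sigma(z)F_\sigma,$$
where the $C_\sigma$ are polynomials in $z$ with operator coefficients. Hence $z-\mathbf T$ is invertible exactly when $Q(z)$ is. Moreover, the condition in the theorem is equivalent to $\Kc(\mathbf T)<\infty$; the region $|z|\ge2$ plays no role once the spectrum lies in $\overline\D$. Necessity follows.

For sufficiency, write $\mathbf T=\mathbf Q_1^{-1}\mathbf Q_0$, where $\mathbf Q_1=\operatorname{diag}(I,\dots,I,Q_s)$ and $\mathbf Q_0$ is a block companion matrix. Both operators have the form described in Hypothesis \ref{H2}, with $m$ replaced by $sm$. The Fourier transform in $j'$ turns $\mathbf T$ into a norm continuous family
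$$T(\eta)=\mathbf Q_1(\eta)^{-1}\mathbf Q_0(\eta),\qquad\eta\in(\R/2\pi\Z)^{d-1},$$
of operators on $H^2$. We have $\Kc(\mathbf T)=\sup_\eta\Kc(T(\eta))$ and $\|\mathbf T^n\|=\sup_\eta\|T(\eta)^n\|$. By Theorem \ref{thMain}, it remains to check that $T(\eta)$ satisfies Hypothesis \ref{H1} with an integer independent of $\eta$.

Fix $\eta$ and drop it from the notation. For $i=0,1$, the interior coefficients of $\mathbf Q_i$ define a Laurent polynomial $A_i$. We have $\mathbf Q_iu=A_iu$ for $u\in\zeta^NH^2$. For all $u\in H^2$, the difference $\mathbf Q_iu-A_iu$ lies in the space $\Bc_0$ of Laurent polynomials with exponents in $[-N,N]$. Since $\mathbf Q_1$ is invertible, the argument of Lemma \ref{lemCauchy} shows that $A_1$ is invertible on $\Sb$.

Set $A:=A_1^{-1}A_0$ and $q:=\zeta^N\det(\zeta^NA_1)$. From $\mathbf Q_1Tu=\mathbf Q_0u$ we get $Tu-Au\in A_1^{-1}\Bc_0$. If $u\in qH^2$, both $u$ and $Au$ lie in $\zeta^NH^2$. Then $\mathbf Q_1Au=A_0u=\mathbf Q_0u$, that is, $Tu=Au$. So \eqref{struct} holds, and Lemma \ref{lemStruct} concludes the proof.\hfill$\Box$

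\subsection{Proof of Corollary \ref{cor}}

The symbol of $T(\eta)$ is $A_1^{-1}A_0$, and the equation $(z-T(\eta))u=f$ reads $(z\mathbf Q_1-\mathbf Q_0)u=\mathbf Q_1f$. Hence the condition
\begin{equation}\label{cond}
(1+\gamma)^{-1}T(\eta)\in\Tc_K\quad\text{for all }\eta
\end{equation}
is semialgebraic in $\gamma\ge0$, $K$ and the coefficients of the scheme. Here we quantify over the points $e^{i\eta_k}\in\Sb$. By Lemma \ref{lemTK} and Theorem \ref{thScheme}, stability means that \eqref{cond} holds for $\gamma=0$ and some $K$. Thus (a) follows from (S1).

For (b) we may assume that the spectral radius of $\mathbf T$ is at most $1$. For $\gamma>0$, let $\kappa(\gamma)$ be the infimum of the numbers $K\ge1$ satisfying \eqref{cond}. This function is finite and semialgebraic, and
$$\kappa(\gamma)\le\Kc\big((1+\gamma)^{-1}\mathbf T\big)\le2\kappa(\gamma).$$
If $\kappa$ stayed bounded as $\gamma\to0$, then $\Kc(\mathbf T)$ would be finite and the scheme would be stable. So (S3) gives $a,\delta>0$ such that, for small $\gamma$,
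$$a\gamma^{-\delta}\le\kappa(\gamma)\le\sup_n(1+\gamma)^{-n}\|\mathbf T^n\|.$$
This is incompatible with $\|\mathbf T^n\|=o(n^\delta)$.\hfill$\Box$

\subsection{Proof of Theorem \ref{thPDE}}

Necessity follows from the Laplace transform. For sufficiency, we replace $P$ by $P-\beta$ and assume $\beta=0$. For $h>0$, let $T_h:=(I-h\Ac)^{-1}$. The identity
$$(z-T_h)^{-1}=z^{-1}+z^{-2}\big(1-z^{-1}-h\Ac\big)^{-1}$$
and the inequality $\Re(1-z^{-1})\ge1-|z|^{-1}$ give $\Kc(T_h)\le K$. The operator $\Ac$ is closed and densely defined. By the Hille--Yosida theorem \cite[Theorem II.3.8]{EN}, it suffices to bound $\|T_h^n\|$ by $CK^2(1+\log K)^{1/2}$, uniformly in $h$ and $n$.

Fix $h$. Since $T_h$ commutes with tangential translations, the tangential Fourier transform decomposes it into operators $T(\eta)$ on $L^2(\R_+;\C^m)$. Set $Q:=I-hP(\partial_1,i\eta)$. For almost every $\eta$, the operator $T=T(\eta)$ satisfies $\Kc(T)\le K$ and
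\begin{equation}\label{fiber}
QTf=f\ \text{ in }\mathscr D'(\R_+)\quad(f\in L^2(\R_+)),\qquad TQ\phi=\phi\quad(\phi\in C_c^\infty(\R_+)).
\end{equation}
To see \eqref{fiber}, test the corresponding identities for $T_h$ on tensor products, with $f$ and $\phi$ in countable dense families.

The second identity gives $\|\phi\|\le\|T\|\|Q\phi\|$. By translation, this holds for all $\phi\in C_c^\infty(\R)$. So the symbol of $Q$ has a bounded inverse on the real line. Let $L$ be the corresponding Fourier multiplier on $L^2(\R)$, and let $L_+$ be its compression to $L^2(\R_+)$.

By \eqref{fiber}, the range of $T-L_+$ consists of solutions of $Qw=0$ on $\R_+$. Also, $T-L_+$ vanishes on $QC_c^\infty(\R_+)$, whose orthogonal complement consists of solutions of the formal adjoint equation $Q^*w=0$. The components of these solutions are annihilated by the nonzero scalar operators $\det Q$ and $\det Q^*$ respectively. They are therefore decaying exponential polynomials. They form spaces whose dimensions, like the degrees of their Laplace transforms, are bounded in terms of $m$ and the order of $P$.

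The Laplace transform, followed by the substitution $\lambda=(1+\zeta)/(1-\zeta)$ and multiplication by a constant multiple of $(1-\zeta)^{-1}$, is a unitary map from $L^2(\R_+;\C^m)$ onto $H^2$. It carries $L_+$ to $P_+A$, where $A$ is a rational matrix function that is bounded on $\Sb$. It carries the exponential polynomials above to rational elements of $H^2$. So $T$ is unitarily equivalent to an operator satisfying Hypothesis \ref{H1}, with $N$ independent of $h$ and $\eta$. Theorem \ref{thMain} gives the required bound.\hfill$\Box$

\section{Optimality of the estimate \eqref{main}}\label{secExample}

The example chains three mechanisms. The boundary amplifies the datum by a factor $K$. A diffusive mode turns it into a signal decaying like $n^{-1/2}$, which produces the logarithm. A transported mode then amplifies this signal by another factor $K$, on a much longer time scale.

On $\ell^2(\N)$, let $\delta$ be the Dirac mass at $0$ and let $S$ be the right shift. Define
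$$(Hw)_j:=\tfrac14(w_{j-1}+2w_j+w_{j+1}),\qquad w_{-1}:=w_0.$$
The operator $H$ is a self-adjoint contraction. By reflection,
$$\langle H^n\delta,\delta\rangle=4^{-n}\Big(\binom{2n}n+\binom{2n}{n+1}\Big),$$
which is comparable to $(n+1)^{-1/2}$ by the classical local limit theorem. In particular $\|H^n\delta\|\lesssim(n+1)^{-1/4}$. For an integer $K\ge2$, set
$$\vartheta:=1-K^{-4},\qquad\varepsilon:=K^{-6},\qquad\rho:=1-\varepsilon,$$
and define
$$T_K(x,w,u,v):=\big(0,\ \ \vartheta Hw+Kx_0\delta,\ \ \rho Su+w_0\delta,\ \ \rho Sv+K\varepsilon\rho Su\big).$$

\emph{The Kreiss constant.} Let $\tau:=|z|-1>0$. The resolvent is block triangular, and each block is a product of diagonal resolvents and coupling terms. The diagonal resolvents have norm at most $1/\tau$. The three couplings have norms at most $K$, $1$ and $1$. So all blocks are $O(K/\tau)$ when $\tau\ge1$.

Let $\tau\le1$ and $\tau':=\tau+K^{-4}$. The Neumann series give
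$$\|(z-\rho S)^{-1}\|\le(\tau+\varepsilon)^{-1},\qquad\|(z-\rho S)^{-1}\delta\|\le(\tau+\varepsilon)^{-1/2},$$
$$|\langle(z-\vartheta H)^{-1}\delta,\delta\rangle|\lesssim\tau'^{-1/2},\qquad\|(\bar z-\vartheta H)^{-1}\delta\|\lesssim\tau'^{-3/4}.$$
The blocks $x\to w$ and $u\to v$ have norm at most $K/\tau$. The blocks $w\to u$ and $x\to u$ are bounded respectively by
$$C(\tau+\varepsilon)^{-1/2}\tau'^{-3/4}\qquad\text{and}\qquad CK(\tau+\varepsilon)^{-1/2}\tau'^{-1/2}.$$
Both quantities are $O(K/\tau)$. Both are also $O(K^3(\tau+\varepsilon)^{-1/2})$. The blocks $w\to v$ and $x\to v$ carry an additional factor of norm at most $K\varepsilon/(\tau+\varepsilon)$, so they are bounded by
$$CK^4\varepsilon(\tau+\varepsilon)^{-3/2}\le CK^4\varepsilon^{1/2}/\tau=CK/\tau.$$
Hence $\Kc(T_K)\le CK$.

\emph{The powers.} Start from $(\delta,0,0,0)$. For $1\le t\le K^4$ we have
$$w_0^t=K\vartheta^{t-1}\langle H^{t-1}\delta,\delta\rangle\ge cKt^{-1/2}.$$
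Take $n:=K^6$ and $j:=n-t-1$, so that $n/2\le j\le n$. Then
$$v^n_j=jK\varepsilon\rho^j\,w_0^t\ge cK^2t^{-1/2}.$$
Summing the squares over $t$ gives $\|T_K^n\|^2\ge cK^4\log K$. This completes the proof of Theorem \ref{thMain}.\hfill$\Box$

\section{Appendix: Proof of auxiliary results}

\subsection{Proof of Lemma \ref{lemStruct}}

Assume Hypothesis \ref{H1}. Let $q$ be the product of $\zeta$ and of the denominators of $A$ and of all the $c_i^\sharp$. If $u\in qH^2$, then $Au\in H^2$. Also $c_i^\sharp u$ is in the Hardy space and vanishes at $0$, so $\langle u,c_i\rangle=0$. Thus $Tu=Au$.

Every element of $H^2$ is the sum of an element of $qH^2$ and of a polynomial of degree less than $\deg q$. We take for $\Bc$ the image of these polynomials under $T-A$. By partial fractions, it consists of rational functions of bounded degree.

Conversely, assume \eqref{struct}. The operator $T-P_+A=P_+(T-A)$ vanishes on $qH^2$, and its range lies in $P_+\Bc$. Take an orthonormal basis $(c_i)$ of the orthogonal complement of $qH^2$, and set $b_i:=(T-P_+A)c_i$. These vectors are rational of bounded degree, and $T=P_+A+\sum_i\langle\cdot,c_i\rangle b_i$.\hfill$\Box$

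\subsection{Proof of Lemma \ref{lemFlat}}

Set $Y_t:=\Pi_t(I-\Pi_t)$, so that $\|\Pi_t\|\le2K$ and $\|Y_t\|\le6K^2$. The resolvent identity reads
$$\Pi_t\Pi_s-\Pi_s=\frac s{t-s}\,(\Pi_s-\Pi_t).$$
For $s\le t/2$, this operator has norm at most $8Ks/t$. Let $\rho:=96K^3$. It follows that
\begin{equation}\label{YPi}
\|Y_t\Pi_s\|\le\frac1{4K},\qquad\|Y_s\Pi_t-Y_s\|\le\frac1{4K}\qquad\text{when }t\ge\rho s.
\end{equation}

Suppose that $\|Y_tf\|>1/K$ at all the points $t_i:=\rho^it_-$, $0\le i\le2^{M+1}$. Set $x_j:=\Pi_{t_{2j}}f$ for $0\le j<2^M$. Let $x$ be an average of vectors $x_j$ with $j\le j_0$, and let $y$ be an average of vectors $x_j$ with $j>j_0$. Put $Y:=Y_{t_{2j_0+1}}$. By \eqref{YPi},
$$\|Yx\|\le\frac1{4K},\qquad\|Yy-Yf\|\le\frac1{4K}.$$
Hence $\|Y(y-x)\|\ge1/(2K)$, and $\|y-x\|\ge1/(12K^3)$.

Apply this to the averages over the two halves of each dyadic block of indices. The parallelogram law gives
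$$\frac{\|x\|^2+\|y\|^2}2\ge\Big\|\frac{x+y}2\Big\|^2+\frac1{576K^6}.$$
We iterate over the $M$ dyadic generations. The mean of the $\|x_j\|^2$ is then at least $M/(576K^6)$, and it is at most $4K^2$. So $M\le2304K^8$, which bounds $t_+/t_-$ in terms of $K$.\hfill$\Box$

\end{document}
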